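\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Thm}[Lem]{Theorem}
\theoremstyle{definition}
\newtheorem{Ex}[Lem]{Example}
\newtheorem{Rk}[Lem]{Remark}
\newtheorem{Def}[Lem]{Definition}
\makeatletter
\let\c@equation\c@Lem
\makeatother
\renewcommand{\theequation}{\theLem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
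\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The homotopy type of $L_{n-1}L_{K(n)}S$ at generic primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The chromatic splitting conjecture predicts the homotopy type of $L_{n-1}L_{K(n)}S$, the spectrum along which the $K(n)$-local sphere is glued to the lower heights. We determine this spectrum for every $n$ and every prime $p>n+1$. It is a smash product of $n$ two-cell complexes, whose attaching maps come from Chern classes of Dieudonn\'e modules. All but the first and the last of these maps are nonzero. We deduce that, for a $p$-completed finite spectrum $Z$ of type $j\leq m<n$, the map $L_mZ\to L_mL_{K(n)}Z$ has a retraction if and only if $2m\leq n+j$, and that in this range Hopkins's wedge decomposition holds. In particular, at these primes, even the weak form of the conjecture fails at every height $n\geq 3$.
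\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $S$ be the $p$-complete sphere, and let $L_m$ be Bousfield localization with respect to $K(0)\vee\cdots\vee K(m)$. Let $E_n$ be the Lubin-Tate spectrum, $\bS_n$ the Morava stabilizer group, and $\bG_n=\bS_n\rtimes\Gal(\F_{p^n}/\F_p)$, so that $L_{K(n)}S\simeq E_n^{h\bG_n}$ \cite{DH}. The spectrum $L_nS$ is the homotopy pullback of $L_{n-1}S$ and $L_{K(n)}S$ over $L_{n-1}L_{K(n)}S$. Thus, to pass from one height to the next, one has to know this overlap.

For a set $I$ of positive integers, put $d(I)=\sum_{i\in I}(2i-1)$, and let $\max\emptyset=0$. Hopkins's chromatic splitting conjecture \cite[Conjecture 4.2]{Hovey} predicts that, for $m<n$,
\begin{equation}\label{csc}
L_mL_{K(n)}S\simeq\bigvee_{I\subseteq\{1,\dots,n\}}\Sigma^{-d(I)}L_{\min(m,\,n-\max I)}S,
\end{equation}
with the unit as the inclusion of the summand $I=\emptyset$. The case $m=n-1$ implies the others. The \emph{weak form} of the conjecture asks only that $L_{n-1}Z\to L_{n-1}L_{K(n)}Z$ have a retraction, for every $p$-completed finite spectrum $Z$.

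Our starting point is Davis's paper \cite{Davis} on the iterated homotopy fixed points of $E_n$. Two of the uses that it records for these spectra are Devinatz's plan \cite{Devinatz} for showing that $\pi_\ast L_{K(n)}S$ has finite type, and the construction in \cite{DH} of a class $\zeta\in\pi_{-1}L_{K(n)}S$. Both belong to the circle of problems around (\ref{csc}); the class $\zeta$ is the one that is predicted for $I=\{1\}$. Finite generation has now been proved \cite{OAIfinite}. In this paper, we determine the overlap itself, when $p>n+1$.

We recall what is known. The conjecture holds for $n=1$, and for $n=2$ at odd primes (see \cite{Hovey,SY,GHM}). At $n=p=2$, only its weak form holds \cite{Beaudry,BGH}. The rational case, $m=0$, is the main theorem of \cite{BSSW}, and \cite{BMR} studies $L_{K(n-1)}L_{K(n)}S$. For $p>n+1$, the preprint \cite{OAIfilt} computes each $L_{K(t)}L_{K(n)}S$, and deduces that $L_{n-1}L_{K(n)}S$ has a \emph{filtration} whose quotients are the predicted summands. It leaves the attaching maps undetermined, and it does not decide whether the unit splits. The companion papers \cite{OAIcounter} show that (\ref{csc}) fails for $n=3$ and $p\geq5$, and that the weak form fails for $n=p\geq 5$ and for $n=p+1\geq 8$.

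The attaching maps turn out to be governed by one phenomenon: the $i$th generator of the cohomology of the stabilizer group extends over $i$ adjacent heights. Let $L_{[a,b]}$ denote localization with respect to $K(a)\vee\cdots\vee K(b)$.

\begin{Thm}\label{extension}
Let $1\leq i\leq p-2$. For every interval $[a,b]\subseteq[1,p-2]$ with at most $i$ elements, there is a class $z_i\in\pi_{1-2i}L_{[a,b]}S$. These classes have the following properties.
\begin{enumerate}
\item[(a)] They are compatible with restriction to subintervals.
\item[(b)] If $b<i$, then $z_i=0$.
\item[(c)] For each $h\leq p-2$, the classes $z_1,\dots,z_h\in\pi_\ast L_{K(h)}S$ come from classes in the stable cohomotopy of $B\bG_h$ whose Hurewicz images generate the algebra $H^\ast_c(\bG_h;\F_p)$.
\end{enumerate}
\end{Thm}

The idea is as follows. A formal group whose height varies in $[a,b]$ has no Dieudonn\'e module of constant rank. It acquires one after it is enlarged to a $p$-divisible group, and two enlargements differ by \'etale pieces of rank at most $b-a$. The class $z_i$ is a version of the $i$th Chern class that does not see pieces of rank less than $i$.

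Now let $p>n+1$ and $1\leq i\leq n$. The class $z_i\in\pi_{1-2i}L_{[n-i+1,n-1]}S$ has a boundary $\partial z_i$ (see Section \ref{summary}), and we define the $S$-module $C_i$ by the cofiber sequence
\[\Sigma^{-2i}L_{n-i}S\overset{\partial z_i}{\longrightarrow}L_{n-1}S\longrightarrow C_i.\]
When $i=1$, the interval is empty and $\partial z_1=0$. The following is our main result.

\begin{Thm}\label{main}
If $p>n+1$, then there is an equivalence of $S$-modules
\[L_{n-1}L_{K(n)}S\simeq C_1\wedge_S C_2\wedge_S\cdots\wedge_S C_n,\]
compatible with the maps from $L_{n-1}S$. The attaching map $\partial z_i$ is zero for $i=1$ and $i=n$, and it has infinite order for $1<i<n$.
\end{Thm}

If every $\partial z_i$ were zero, then this formula would expand to (\ref{csc}). Since the attaching maps are known, we can say exactly how much of the conjecture is true.

\begin{Thm}\label{criterion}
Let $p>n+1$, let $0\leq j\leq m<n$, and let $Z$ be the $p$-completion of a finite spectrum of type $j$. The following are equivalent.
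\begin{enumerate}
\item[(a)] $2m\leq n+j$.
\item[(b)] The map $L_mZ\to L_mL_{K(n)}Z$ has a retraction.
\item[(c)] This map is the inclusion of the summand $I=\emptyset$ in a decomposition
\[L_mL_{K(n)}Z\simeq\bigvee_{I\subseteq\{1,\dots,n\}}\Sigma^{-d(I)}L_{\min(m,\,n-\max I)}Z.\]
\end{enumerate}
\end{Thm}

\begin{Cor}
Let $p>n+1$. Hopkins's decomposition $(\ref{csc})$ holds if and only if $2m\leq n$. The weak form of the conjecture holds for $Z$ if and only if $Z$ has type at least $n-2$. In particular, it fails for the sphere whenever $n\geq3$, and for the mod $p$ Moore spectrum whenever $n\geq4$.
\end{Cor}

Section \ref{summary} collects the background material. Sections \ref{sphere}--\ref{spectra} prove Theorem \ref{extension}, and Section \ref{proofs} deduces Theorems \ref{main} and \ref{criterion}. That deduction uses the height-by-height calculation of the preprint \cite{OAIfilt}, which is stated below as part of Theorem \ref{basis}. Theorem \ref{extension}, and the failure of the weak form for the sphere, do not depend on it. We prove nothing about the primes $p\leq n+1$.

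Several ideas come from elsewhere. The normalization of classes on $\bS_n$ by a regulator and a volume computation, based on \cite{HK,HSo}, is used in \cite{OAIfilt}; Section \ref{single} carries it out for our classes. Homotopy fixed points for Galois actions on $BU(r)$ go back to Sullivan, Quillen and Friedlander (see \cite{BM}). Lemma \ref{drinfeld} is a form of Drinfeld's lemma, and Proposition \ref{descent} is modelled on Quillen's Theorem A. The comparison of adjacent heights through $p$-divisible groups is also the theme of \cite{BMR}.

Throughout, $p$ is odd, $k=\overline{\F}_p$, and $W=W(k)$. The cohomology of a profinite group is continuous, and the cohomology of a scheme or stack with constant or Tate twisted coefficients is \'etale.

\section{A summary of the background material}\label{summary}

We set $L_{[a,b]}=0$ if $a>b$. For $a\geq1$ and an $E(b)$-local spectrum $Y$, we have $L_{[a,b]}Y\simeq\holim_M Y\wedge M$, where $M$ runs through the finite spectra of type at least $a$ under $S^0$. Also, there is a natural fiber sequence
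\begin{equation}\label{fracture}
\Hom(L_{a-1}S^0,Y)\longrightarrow Y\longrightarrow L_{[a,b]}Y
\end{equation}
(see \cite{Hovey} and \cite[Section 7]{HS}). If $Y$ is an $S$-module, then the boundary of a class $z\in\pi_rL_{[a,b]}Y$ is an $S$-module map $\partial z\colon\Sigma^{r-1}L_{a-1}S\to Y$. It is null if and only if $z$ lifts to $\pi_rY$.

We use the $\infty$-category of $p$-profinite spaces \cite[Section 3]{DAG}, which has all limits and colimits. A map in it is an equivalence if and only if it is an isomorphism on mod $p$ cohomology. The underlying space functor preserves limits and detects equivalences. For a $p$-profinite space $Y$, we put
\[C^\ast(Y;S)=\holim_{m,e}C^\ast(Y;\tau_{\leq m}(S/p^e)).\]
The homotopy groups of this ring spectrum are the stable cohomotopy groups of $Y$.

If $\cX$ is a functor from rings to spaces, then $\cX^\wedge$ denotes the colimit of the $p$-profinite \'etale homotopy types of the affine schemes over $\cX$. Thus, $H^\ast(\cX^\wedge;\F_p)=H^\ast(\cX;\F_p)$. In characteristic $p$, it suffices to use perfect affine schemes, and $R\Gamma(\cX;\F_p)$ is the fiber of $\mathrm{Frob}-1$ on $R\Gamma(\cX;\cO)$. We also write $Y^\wedge$ for the $p$-profinite completion of a space, and we abbreviate $(B\bS_h)^\wedge$ to $B\bS_h$.

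Let $p>h+1$. Dotto and Le Hung \cite{DLH} prove that $H^\ast(\bS_h;\F_p)$ is an exterior algebra on generators of degrees $1,3,\dots,2h-1$. By Lazard \cite{Lazard}, $H^\ast(\bS_h;\Q_p)$ has the same dimension, so $H^\ast(\bS_h;\Z_p)$ is torsion-free. The Galois group has order prime to $p$. It acts trivially on these groups, because it acts by inner automorphisms of the division algebra. Thus, we have a ring map
\begin{equation}\label{constant}
C^\ast(B\bS_h;S)\simeq C^\ast(B\bG_h;S)\longrightarrow E_h^{h\bG_h}\simeq L_{K(h)}S.
\end{equation}

\begin{Def}
A \emph{system of generators} at height $h$ is a sequence of classes $u_i\in\pi_{1-2i}C^\ast(B\bS_h;S)$, for $1\leq i\leq h$, whose Hurewicz images in $H^\ast(\bS_h;\F_p)$ have nonzero product. We write $u_I=\prod_{i\in I}u_i$.
\end{Def}

If the product is nonzero, then the $2^h$ monomials are linearly independent mod $p$. Hence, the $u_I$ form a basis of the $S$-module $C^\ast(B\bS_h;S)$.

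\begin{Thm}[\cite{BSSW,OAIfilt}]\label{basis}
Let $p>h+1$ and $0\leq t<h$. For any system of generators, the map
\[(u_I)\colon\bigvee_{I\subseteq\{1,\dots,h-t\}}\Sigma^{-d(I)}S\longrightarrow L_{K(h)}S\]
is a $K(t)$-equivalence.
\end{Thm}

\begin{proof}
For $t=0$, this says that (\ref{constant}) is a rational equivalence, which follows from \cite[Theorems A and B]{BSSW}. For $t>0$, it is \cite[Theorem 1.1(b)]{OAIfilt}, for the system of generators that is described in Section 1.2 of that paper.

Let $(u_i')$ be another system, and write $u_i'=\sum_Ia_Iu_I$, with $a_I\in\pi_\ast S$. Coefficients of positive degree vanish in $K(t)$-homology. The remaining terms are $a_{\{i\}}u_i$ and monomials in $u_1,\dots,u_{i-1}$. The coefficient $a_{\{i\}}$ is a unit, since otherwise $u'_1\cdots u'_i$ would vanish in mod $p$ cohomology. Thus, the monomials indexed by the subsets of $\{1,\dots,h-t\}$ have the same span in $K(t)$-homology for both systems.
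\end{proof}

\section{A sphere of homotopy fixed points}\label{sphere}

Fix $i$ with $2\leq i\leq p-2$. In this section, we construct spaces $X_r$ that will receive the characteristic classes of isocrystals of rank $r$.

Let $\LL_0$ be the maximal pro-$p$ extension of $\Q_p(\mu_p)$, and let $\LL$ be its completion. The field $\LL$ is perfectoid. We have $H^s(\LL;\F_p)=0$ for $s>0$: in degree one, by maximality, and in degree two, because the Brauer group has no $p$-torsion. Write $\Gal(\LL_0/\Q_p)=P\rtimes\Delta$, where $P$ is a pro-$p$ group and $\Delta$ has order $p-1$. The cyclotomic character restricts to the Teichm\"uller character $\epsilon$ of $\Delta$. By local duality and the Euler characteristic formula, $H^\ast(\Q_p;\Z_p(i))$ is a copy of $\Z_p$ in degree one. Let $\kappa$ be a generator.

Let $\Gamma=\Z_p\rtimes\Delta$, where $\Delta$ acts through $\epsilon^i$. We regard $\Gamma$ as a discrete group, and we write $\gamma$ for $1\in\Z_p$. Let $A$ be a finitely generated $\Z_p$-module on which $\Gamma$ acts through $\epsilon^j$, with $1\leq j\leq p-2$. Since $B\Z\to B\Z_p$ is a mod $p$ homology equivalence,
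\begin{equation}\label{gammacoh}
H^s(\Gamma;A)\cong\begin{cases}A,&\text{if $s=1$ and $j=i$;}\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
The isomorphism is given by evaluating a cocycle at $\gamma$.

\begin{Lem}\label{gamma}
There is a homomorphism $\Gamma\to\Gal(\LL_0/\Q_p)$ under which the cyclotomic character pulls back to $\epsilon$, and $\kappa$ pulls back to a generator of $H^1(\Gamma;\Z_p(i))$.
\end{Lem}

\begin{proof}
The reduction of $\kappa$ restricts to a nonzero $\Delta$-equivariant homomorphism $\theta\colon P\to\F_p(i)$. By compactness, there is a minimal closed $\Delta$-stable subgroup $P'$ on which $\theta$ is nonzero. The Frattini quotient of $P'$ is a product of characters of $\Delta$, so minimality forces it to be $\F_p(i)$. Thus, $P'$ is procyclic, and $\Delta$ acts on it through $\epsilon^i$. We send $\gamma$ to a generator of $P'$. The cyclotomic character is trivial on $P'$, since it is invariant under conjugation and $\epsilon^i\neq1$.
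\end{proof}

From now on, $\Gamma$ acts on $\LL$ through this homomorphism.

\begin{Def}
For a stack $\cF$ over $\Q_p$, let
\[X(\cF)=((\cF_\LL)^\wedge)^{h\Gamma},\]
the limit being formed in $p$-profinite spaces. We put $X_r=X(BGL_r)$.
\end{Def}

Since $\LL$ contains $\mu_p$ and has no higher mod $p$ cohomology, Artin's comparison theorem gives $(BGL_{r,\LL})^\wedge\simeq BU(r)^\wedge$. The trivial bundle gives a $\Gamma$-fixed base point. Similarly, if $Q$ is a parabolic subgroup with Levi quotient $\prod_l GL_{r_l}$, then
\begin{equation}\label{levi}
X(BQ)\simeq\prod_lX_{r_l},
\end{equation}
because unipotent groups are acyclic in characteristic zero.

The \'etale Chern class $c_i$ lies in the Borel cohomology $H^{2i}_\Gamma(BU(r)^\wedge;\Z_p(i))$. It pulls back to $H^{2i}_\Gamma(X_r;\Z_p(i))$, where $\Gamma$ acts trivially on $X_r$.

\begin{Prop}\label{Xr}
The spaces $X_r$ have the following properties.
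\begin{enumerate}
\item[(a)] If $r<i$, then $X_r$ is contractible.
\item[(b)] The stabilization maps $X_i\to X_{i+1}\to\cdots\to X_{p-2}$ are equivalences, and $X_i\simeq(S^{2i-1})^\wedge$.
\item[(c)] For $i\leq r\leq p-2$, the pullback of $c_i$ to $X_r$ is a unit multiple of $\iota\times\kappa$, where $\iota$ is the fundamental class of the sphere.
\end{enumerate}
\end{Prop}

\begin{proof}
The map $BU(r-1)^\wedge\to BU(r)^\wedge$ is pointed and equivariant, with fiber $(S^{2r-1})^\wedge$. The fundamental class of the fiber transgresses to $c_r$, so an element $g\in\Gamma$ acts on the fiber with degree $\epsilon(g)^r$. Since $p$ is odd, this sphere is an $H$-space. Hence, $g$ acts on all of its homotopy groups by the scalar $\epsilon(g)^r$.

It follows that, for $r\leq p-2$, each $\pi_tBU(r)^\wedge$ has a finite filtration by $\Gamma$-modules whose quotients have characters $\epsilon^j$, with $1\leq j\leq r$. By (\ref{gammacoh}), the cohomology of any module with such a filtration is concentrated in degree one. Therefore, $H^1(\Gamma;-)$ is exact on these modules, $X_r$ is connected, and
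\[\pi_{t-1}X_r\cong H^1(\Gamma;\pi_tBU(r)^\wedge).\]
Now apply $H^1(\Gamma;-)$ to the long exact sequences of the fibrations above. The sphere $S^{2r-1}$ contributes only when $r=i$. This proves (a) and the first part of (b). It also shows that the boundary map gives an isomorphism
\begin{equation}\label{piX}
\pi_{t-1}X_i\cong H^1(\Gamma;\pi_{t-1}(S^{2i-1})^\wedge)\cong\pi_{t-1}(S^{2i-1})^\wedge.
\end{equation}

The same filtration shows that $(BU(i)^\wedge)^{h\Delta}$ is contractible. Thus, a point of $X_i$ comes with a canonical path to the base point of $BU(i)^\wedge$. This path, its translate by $\gamma$, and the $\gamma$-fixed structure on the point form a loop. We obtain a map
\[X_i\to\Omega BU(i)^\wedge\simeq U(i)^\wedge\to(S^{2i-1})^\wedge\]
that induces (\ref{piX}), and so it is an equivalence.

For (c), the group $H^{2i}_\Gamma(X_r;\Z_p(i))$ is free of rank one on $\iota\times\kappa$. The generator of $\pi_{2i-1}X_r$ is a cocycle whose value at $\gamma$ generates $\pi_{2i}BU(r)^\wedge$. On this generator, $c_i$ takes the value $\pm(i-1)!$, which is a unit.
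\end{proof}

\section{Characteristic maps of isocrystals}\label{isocrystals}

Let $R$ be a perfect $\F_p$-algebra, and let $\varphi$ denote the Frobenius of $R$ and of $W(R)$. We form the quotient prestacks
\[Y_R=\Spec(W(R)[1/p])/\varphi^\Z,\qquad Y_{R,\LL}=\Spec((W(R)\widehat\otimes_{\Z_p}\cO_\LL)[1/p])/\varphi^\Z.\]
A vector bundle on $Y_R$ is an \emph{isocrystal} over $R$. The group $\Gamma$ acts on $Y_{R,\LL}$, over $Y_R$.

Since $(W(R),p)$ is a henselian pair, $(\Spec R)^\wedge\to(\Spec W(R))^\wedge$ is an equivalence \cite{Gabber}. Also, $\varphi$ acts on the \'etale topos of $R$ by a functor that is canonically isomorphic to the identity. Thus, there is a natural $\Gamma$-invariant map
\[q\colon(Y_{R,\LL})^\wedge\to(\Spec W(R)/\varphi^\Z)^\wedge\simeq(\Spec R/\varphi^\Z)^\wedge\to(\Spec R)^\wedge.\]

\begin{Lem}\label{drinfeld}
The map $q$ is an equivalence.
\end{Lem}

\begin{proof}
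The ring $(W(R)\widehat\otimes\cO_\LL)[1/p]$ is perfectoid, and its tilt is $R\widehat\otimes_{\F_p}\LL^\flat$. Tilting preserves \'etale cohomology, functorially \cite[Theorem 2.2.7]{CS}. Let $\varphi'$ be the Frobenius of $\LL^\flat$, so that $\varphi\varphi'$ is the absolute Frobenius of the tilt. By Artin-Schreier theory, $R\Gamma(Y_{R,\LL};\F_p)$ is the cohomology of the group $\langle\varphi,\varphi\varphi'\rangle=\langle\varphi,\varphi'\rangle$, free abelian on the indicated symbols, with coefficients in $R\widehat\otimes\LL^\flat$.

Choose an $\F_p$-basis of $R$. Then $R\widehat\otimes\LL^\flat$ consists of the families of elements of $\LL^\flat$ that tend to zero. The map $\varphi'-1$ is surjective on $\LL^\flat$, because $H^1(\LL^\flat;\F_p)=H^1(\LL;\F_p)=0$, and it is an isometric bijection on the maximal ideal. Hence, it is surjective on $R\widehat\otimes\LL^\flat$, with kernel $R$. Thus, $R\Gamma(Y_{R,\LL};\F_p)$ is naturally the fiber of $\varphi-1\colon R\to R$, as is $R\Gamma(\Spec R;\F_p)$.

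In particular, the source and target of $q^\ast$ satisfy descent for ind-\'etale hypercovers. So we may assume that $\varphi-1$ is surjective on $R$. Then both are concentrated in degree zero, where they are spanned by the idempotents of $R$, and $q^\ast$ takes each idempotent to itself.
\end{proof}

Let $\cF$ be a stack over $\Q_p$. A map $Y_R\to\cF$ gives a $\Gamma$-equivariant map $Y_{R,\LL}\to\cF_\LL$. By Lemma \ref{drinfeld}, it therefore gives a \emph{characteristic map}
\begin{equation}\label{char}
(\Spec R)^\wedge\longrightarrow X(\cF),
\end{equation}
naturally in $R$ and in $\cF$. We will apply this to flags of isocrystals.

\section{Formal groups and chains of $p$-divisible groups}\label{chains}

All stacks in this section are over $k$, except for the flag stacks $\cF_\sigma$. Let $\cM^{[a,b]}$ be the stack of one-dimensional formal groups for which $v_1=\cdots=v_{a-1}=0$ and the height is everywhere at most $b$. Thus, $\cM^{[h,h]}=B\bS_h$.

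By a \emph{chain} in $[a,b]$, we mean a sequence $\sigma=(h_0\leq\cdots\leq h_s)$ of elements of $[a,b]$. Let $\cB_\sigma$ be the stack of diagrams
\[\cG_0\hookrightarrow\cG_1\hookrightarrow\cdots\hookrightarrow\cG_s\]
of one-dimensional $p$-divisible groups in which $\cG_l$ has height $h_l$, the cokernels are \'etale, and the formal group of $\cG_0$ lies in $\cM^{[a,b]}$. All the $\cG_l$ have the same formal group. By omitting and repeating terms, the stacks $\cB_s=\coprod_\sigma\cB_\sigma$ form a simplicial stack, augmented over $\cM^{[a,b]}$.

\begin{Lem}\label{flat}
The stack $\cB_\sigma$ has an fpqc cover by an affine scheme, with affine \v{C}ech nerve, that is flat over $\cM^{[a,b]}$.
\end{Lem}

\begin{proof}
The stack of one-dimensional $p$-divisible groups of height $h$ is the limit of the stacks of truncated groups. These are smooth and of finite type, with affine diagonals and smooth surjective transition maps (see \cite[Section 1]{Lau}). So it has an affine fpqc cover of the required kind. At a point where the formal group has height $h'$, the Hasse invariants $v_1,\dots,v_{h'-1}$ are part of a coordinate system on the deformation space, and $v_{h'}$ is a unit. By Landweber's criterion, the cover is flat over the stack of formal groups (compare \cite[Section 8.1]{BL}). Base change proves the lemma for $s=0$.

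In general, consider the map $\cB_{(h_0)}\to\cB_\sigma$ that sends $\cG$ to the chain formed by the groups $\cG\times(\Q_p/\Z_p)^{h_l-h_0}$. Its fiber classifies a trivialization of the flag of \'etale groups $\cG_l/\cG_0$, together with a splitting of $\cG_s\to\cG_s/\cG_0$. This is a limit of finite faithfully flat covers. Hence, the map is affine and faithfully flat.
\end{proof}

\begin{Prop}\label{descent}
The map $\colim_\sigma(\cB_\sigma)^\wedge\to(\cM^{[a,b]})^\wedge$ is an equivalence.
\end{Prop}

\begin{proof}
Call a quasi-coherent sheaf $\cN$ on $\cM^{[a,b]}$ \emph{good} if
\[R\Gamma(\cM^{[a,b]};\cN)\to\Tot R\Gamma(\cB_\bullet;\cN)\]
is an equivalence. By Artin-Schreier theory, it suffices to show that $\cO$ is good. By Lemma \ref{flat}, good sheaves are closed under filtered colimits, and they satisfy two-out-of-three in short exact sequences.

Over the stratum $\cM^{[h,h]}$, the formal group $H$ is itself a $p$-divisible group of height $h$. Every $p$-divisible group with formal group $H$ contains $H$, with \'etale quotient \cite[II.4.9]{Messing}. Inserting $H$ at the start of a chain therefore gives an extra degeneracy for the restriction of $\cB_\bullet\to\cM^{[a,b]}$ to this stratum. The inclusion of the stratum is affine, so every sheaf pushed forward from it is good.

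Let $\omega$ be the line bundle of invariant differentials and $I_h=(v_1,\dots,v_{h-1})$. We show that $\omega^t/I_h$ is good for all $t$, by descending induction on $h$. For $h=b$, it is pushed forward from a stratum. For $h<b$, we use the exact sequence
\[0\to\omega^t/I_h\to v_h^{-1}\omega^t/I_h\to\omega^t/(I_h,v_h^\infty)\to0.\]
The middle term is pushed forward from a stratum. The last term is a union of iterated extensions of sheaves $\omega^{t'}/I_{h+1}$. The case $h=a$, $t=0$ completes the proof.
\end{proof}

The Dieudonn\'e module of the Honda formal group is an $\bS_h$-equivariant isocrystal of rank $h$. Its characteristic map is a map $B\bS_h\to X_h$.

\begin{Thm}\label{map}
Let $[a,b]\subseteq[1,p-2]$ have at most $i$ elements. Then there is a map
\[z\colon(\cM^{[a,b]})^\wedge\longrightarrow X_b.\]
Up to homotopy, these maps are compatible with the inclusions of subintervals and the stabilization maps. For $a=b=h$, the map $z$ is the characteristic map $B\bS_h\to X_h$.
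\end{Thm}

\begin{proof}
Let $\cF_\sigma$ be the stack over $\Q_p$ of flags of vector bundles $V_0\subseteq\cdots\subseteq V_s$ of ranks $h_0,\dots,h_s$. Over a perfect ring $R$, the covariant Dieudonn\'e functor is exact and takes a $p$-divisible group of height $h$ to an isocrystal of rank $h$ \cite{BBM}. So it takes an $R$-point of $\cB_\sigma$ to a map $Y_R\to\cF_\sigma$. By (\ref{char}), we obtain maps $(\cB_\sigma)^\wedge\to X(\cF_\sigma)$, natural in $\sigma$. By Proposition \ref{descent}, these give a map
\[(\cM^{[a,b]})^\wedge\to\colim_\sigma X(\cF_\sigma).\]

By (\ref{levi}),
\[X(\cF_\sigma)\simeq X_{h_0}\times X_{h_1-h_0}\times\cdots\times X_{h_s-h_{s-1}}.\]
Each difference $h_l-h_{l-1}$ is at most $b-a<i$. Thus, by Proposition \ref{Xr}(a), the projection $X(\cF_\sigma)\to X_{h_0}$ is an equivalence.

The functor $\sigma\mapsto h_0$ exhibits the poset $[a,b]$ as the localization of its opposite category of simplices at the maps that preserve the first vertex (see \cite[Section 7.3]{Cisinski}). Therefore, $\sigma\mapsto X(\cF_\sigma)$ descends to a functor $h\mapsto X_h$ on $[a,b]$ with the same colimit. Its transition maps are the stabilization maps, since $V\mapsto(V\subseteq V\oplus\cO^{h'-h})$ is a section of $\cF_{(h,h')}\to BGL_h$. The poset has a terminal object, so the colimit is $X_b$.

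The whole construction is natural for inclusions of intervals. When $a=b$, all the chains are degenerate, which gives the last assertion.
\end{proof}

\section{The classes at a single height}\label{single}

Let $h\leq p-2$. We now show that the characteristic maps, as $i$ varies, produce a system of generators at height $h$.

Write $\bS_h=\cO_D^\times$, where $D$ is the division algebra of invariant $1/h$. The Dieudonn\'e module identifies $\cO_D\otimes W$ with an Iwahori order in $M_h(W)$. Let $p_i\in H^{2i-1}(\mathfrak{gl}_h)$ be the primitive class that is the suspension of the $i$th Chern class, as in \cite{HK}. It is a rational multiple of the alternating sum of the traces of $(2i-1)$-fold products. So Lazard's isomorphism makes it a class in $H^{2i-1}(\bS_h;\Q_p)$.

For $2\leq i\leq h$, let
\[u_i\in\pi_{1-2i}C^\ast(B\bS_h;S)\]
be the class of the map $B\bS_h\to X_h\simeq(S^{2i-1})^\wedge$, where $X_h$ is formed for this value of $i$. Let $u_1$ be the class of the map $B\bS_h\to B\Z_p\simeq(S^1)^\wedge$ that is given by $p^{-1}\log\mathrm{Nrd}$. Let $x_i\in H^{2i-1}(\bS_h;\Z_p)$ be the Hurewicz image of $u_i$.

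\begin{Lem}\label{regulator}
The class $x_i$ is a $p$-adic unit times $p^{-i}p_i$.
\end{Lem}

\begin{proof}
This is clear for $i=1$, so let $i\geq2$. The cohomology $H^\ast(W[1/p];\Z_p(i))$ is concentrated in degree one. There, the Bloch-Kato exponential identifies it with the lattice
\[(1-\varphi/p^i)^{-1}W=p^iW;\]
this is the Fontaine-Laffaille description for $i\leq p-2$ \cite[Section 4]{BK}. The same then holds with $W$ replaced by the ring $C(T,W)$ of continuous functions on a profinite set $T$, as one sees by reducing the coefficients modulo powers of $p$. Taking $\varphi$-invariants, we see that we may choose $\kappa=\exp(p^i)$.

Let $Y$ be the colimit of the simplicial prestack $Y_{C(\bS_h^\bullet,k)}$. By the previous paragraph, multiplication by $\kappa$ is an isomorphism
\[H^{2i-1}(\bS_h;\Z_p)\cong H^{2i}(Y;\Z_p(i)).\]
The Dieudonn\'e module is a vector bundle on $Y$. Write its Chern class as $c_i=\xi\kappa$. By Lemma \ref{gamma} and Proposition \ref{Xr}(c), $x_i$ is a unit multiple of $\xi$. To identify $\xi$, we may forget $\varphi$, invert $p$, and restrict to the open subgroup $U=1+p\cO_D$. It then suffices to prove that $c_i=\pm\exp(p_i)$ for the tautological bundle of $U\subseteq 1+pM_h(W)$.

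This is the theorem of Huber and Kings \cite{HK}. Since they state it for the underlying discrete group, we go through the argument with continuous cochains. The \'etale Chern class is the image of the syntomic Chern class of $B_\bullet GL_h$, which lifts the de Rham Chern class \cite[Section 2]{HK}. After inverting $p$, syntomic cohomology sits in a natural fiber sequence
\[R\Gamma(V;\Omega^\bullet/\Fil^i)[-1]\to R\Gamma_{\mathrm{syn}}(V;i)\to R\Gamma_{\mathrm{crys}}(V_k)^{\varphi=p^i}\]
(see also \cite[Section 6]{AMMN}). For $V=\mathrm{Spf}\,C(U^s,W)$, the third term vanishes and the first map induces $\exp$.

The map from these formal schemes to $B_\bullet GL_h$ factors through $B_\bullet\cD$, where $\cD$ is the completed divided power envelope of the identity in $GL_h$. By the Poincar\'e lemma, the de Rham complex of $\cD^s$ is a resolution of $W$. It computes the crystalline cohomology of the point, so the third term vanishes for $B_\bullet\cD$ as well. Thus, $c_i=\exp(\beta)$, where $\beta$ is, up to sign, the pullback of the unique class in
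\[H^{2i-1}(B_\bullet\cD;\Omega^\bullet/\Fil^i)[1/p]\]
whose boundary is the de Rham Chern class. The image of this class in $H^{2i-1}(B_\bullet\cD;\cO)[1/p]$ is represented by an analytic cocycle. By \cite[Sections 3 and 4]{HK}, Lazard's isomorphism takes it to the suspension of the Chern class, which is $p_i$.
\end{proof}

\begin{Prop}\label{system}
The classes $u_1,\dots,u_h$ form a system of generators.
\end{Prop}

\begin{proof}
Let $\nu$ be a generator of the top exterior power of the dual of $M_h(\Z)$. By \cite{HSo}, the product $p_1\cdots p_h$ is $\pm(\prod_{j<h}j!)\,\nu$, and the factor is a unit. So, by Lemma \ref{regulator}, $x_1\cdots x_h$ is a unit multiple of $p^{-h(h+1)/2}\nu$.

The group $U=1+p\cO_D$ is uniform. By the integral Lazard isomorphism \cite{HKN}, $H^{h^2}(U;\Z_p)$ is generated by the volume form of its Lie algebra $p\cO_D$. The lattice $p\cO_D\otimes W$ has colength $h^2+h(h-1)/2$ in $M_h(W)$. Hence, this generator is a unit multiple of $p^{-h^2-h(h-1)/2}\nu$.

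The group $\bS_h$ is an orientable Poincar\'e duality group of dimension $h^2$. So a generator of $H^{h^2}(\bS_h;\Z_p)$ restricts to $[\bS_h:U]$ times a generator for $U$. The $p$-part of this index is $p^{h(h-1)}$, and
\[h(h-1)-h^2-h(h-1)/2=-h(h+1)/2.\]
Thus, $x_1\cdots x_h$ generates $H^{h^2}(\bS_h;\Z_p)$, and so it is nonzero mod $p$.
\end{proof}

\section{A proof of Theorem \ref{extension}}\label{spectra}

It remains to pass from the stable cohomotopy of $\cM^{[a,b]}$ to homotopy groups of local spheres.

\begin{Lem}\label{rho}
For $1\leq a\leq b\leq p-2$, there are maps of spectra
\[\rho\colon C^\ast((\cM^{[a,b]})^\wedge;S)\longrightarrow L_{[a,b]}S,\]
compatible with restriction to subintervals. For $a=b$, the map $\rho$ is $(\ref{constant})$.
\end{Lem}

\begin{proof}
Let $\WW$ be the spherical Witt vectors of $k$, and let $A$ be an even periodic commutative $\WW$-algebra. Let $U_A\subseteq\Spec\pi_0A$ be the complement of the locus $p=v_1=\cdots=v_b=0$. Let $V_A\subseteq U_A$ be the closed subscheme $p=v_1=\cdots=v_{a-1}=0$. The \'etale structure sheaf $\cO$ of $A$ (see \cite[Section 7.5]{HA}) satisfies $\Gamma(U_A;\cO)=L_bA$.

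Let $M$ be a finite spectrum of type at least $a$. On $U_A$, the homotopy sheaves of $\cO\wedge M$ are quasi-coherent and supported on $V_A$. Therefore, $\cO\wedge M$ is the limit of its Postnikov truncations, and these are pushed forward from the \'etale site of $V_A$. The unit gives maps from the constant sheaf $\tau_{\leq m}M$ on $V_A$ to $\tau_{\leq m}(\cO\wedge M)$. The homotopy groups of $M$ are finite $p$-groups. So, on taking sections and the limit over $m$, we obtain a map
\[C^\ast(V_A^\wedge;S)\wedge M\to L_bA\wedge M.\]
The limit over all $M$ under $S^0$ gives a map $C^\ast(V_A^\wedge;S)\to L_{[a,b]}A$. It is natural in $A$ and in the interval.

Apply this to $A^\bullet=\WW\wedge MP^{\wedge(\bullet+1)}$, where $MP$ is periodic complex bordism. The schemes $V_{A^\bullet}$ form the \v{C}ech nerve of an fpqc cover of $\cM^{[a,b]}$. Also, $\Tot L_{[a,b]}A^\bullet\simeq L_{[a,b]}\WW$, because $L_bS^0$ is $MP$-nilpotent \cite[Chapter 8]{Ravenel}. Totalization therefore gives a map
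\[C^\ast((\cM^{[a,b]})^\wedge;S)\to L_{[a,b]}\WW.\]
The spectrum $\WW$ is the $p$-completion of a wedge of copies of $S^0$, and the unit can be taken to be one of the summands. We fix a retraction $\WW\to S$, and use it to define $\rho$.

Suppose that $a=b=h$. By comparing both resolutions with their smash product, we may replace $A^\bullet$ with the Amitsur complex of the $\WW$-algebra $E_h(k)$, the Lubin-Tate spectrum over $k$. Then $V_{A^s}=\Spec C(\bS_h^s,k)$, and our map is the one induced on continuous $\bS_h$-cochains by the unit $S\to E_h(k)$. This is the composite of (\ref{constant}) with $L_{K(h)}S\to L_{K(h)}\WW$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
For $i=1$, the interval is a single height $h$, and we let $z_1$ be the image of $u_1$ under (\ref{constant}). Up to a unit, this is the class $\zeta$ of \cite{DH}.

For $i\geq2$, Theorem \ref{map} and Proposition \ref{Xr}(b) give a map
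\[(\cM^{[a,b]})^\wedge\to X_b\to X_{p-2}\simeq(S^{2i-1})^\wedge.\]
Let $z_i$ be the image under $\rho$ of the resulting stable cohomotopy class. Part (a) follows from the compatibilities in Theorem \ref{map} and Lemma \ref{rho}. If $b<i$, then $X_b$ is contractible, which gives (b). At a single height $h\geq i$, the class $z_i$ is the image of $u_i$ under (\ref{constant}). So (c) follows from Proposition \ref{system}.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{criterion}, and an example}\label{proofs}

Let $p>n+1$. For $h\leq n$, we write $y_i^{(h)}$ for the class $z_i\in\pi_{1-2i}L_{K(h)}S$. By Proposition \ref{system}, Theorem \ref{basis} applies to $y_1^{(h)},\dots,y_h^{(h)}$.

\begin{proof}[Proof of Theorem \ref{main}]
Put $T=L_{n-1}L_{K(n)}S$, and let $Q$ be the cofiber of the unit $L_{n-1}S\to T$. Fix $i$, let $a=n-i+1$, and let $y_i\in\pi_{1-2i}T$ be the image of $y_i^{(n)}$.

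The interval $[a,n]$ has $i$ elements. So $y_i^{(n)}$ and $z_i\in\pi_{1-2i}L_{[a,n-1]}S$ are restrictions of a single class in $\pi_{1-2i}L_{[a,n]}S$. Consequently, $y_i$ and $z_i$ have the same image in $\pi_{1-2i}L_{[a,n-1]}T$.

Apply (\ref{fracture}), with $b=n-1$, to the cofiber sequence $L_{n-1}S\to T\to Q$. In the resulting $3\times3$ diagram, the compatible pair $(y_i,z_i)$ gives a class
\[w\in\pi_{1-2i}\Hom(L_{a-1}S^0,Q)\]
that lifts the image of $y_i$ in $Q$, and whose boundary is $\pm\partial z_i$. We regard $w$ as an $S$-module map $\Sigma^{1-2i}L_{n-i}S\to Q$. Then the pullback of $T\to Q$ along $w$ is $C_i$. We obtain a map $f_i\colon C_i\to T$ that extends the unit. We also obtain a lift $\tilde y_i\in\pi_{1-2i}C_i$ of $y_i$, which maps to the generator of the top cell $\Sigma^{1-2i}L_{n-i}S$.

Multiplying the $f_i$ in the ring $T$ gives a map
\[f\colon C_1\wedge_S\cdots\wedge_SC_n\to T.\]
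Let $0\leq t<n$. If $i\leq n-t$, then $(1,\tilde y_i)\colon S\vee\Sigma^{1-2i}S\to C_i$ is a $K(t)$-equivalence. If $i>n-t$, then $S\to C_i$ is a $K(t)$-equivalence. Hence, the products of the $\tilde y_i$ give a $K(t)$-equivalence
\[\bigvee_{I\subseteq\{1,\dots,n-t\}}\Sigma^{-d(I)}S\to C_1\wedge_S\cdots\wedge_SC_n.\]
Its composite with $f$ is a $K(t)$-equivalence, by Theorem \ref{basis}. Thus, $f$ is a $K(t)$-equivalence for all $t<n$. Its source and target are $E(n-1)$-local, so it is an equivalence.

We have $\partial z_1=0$ by definition, and $\partial z_n=0$ by Theorem \ref{extension}(b). Let $1<i<n$. If a nonzero multiple of $\partial z_i$ vanished, then the same multiple of $z_i$ would lift to the torsion group $\pi_{1-2i}L_{n-1}S$. But $z_i$ restricts to $y_i^{(n-1)}$, which has infinite order, by the case $t=0$ of Theorem \ref{basis}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
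It is clear that (c) implies (b).

Assume (a). We claim that, for each $i$, the composite
\begin{equation}\label{attach}
\Sigma^{-2i}L_{n-i}S\overset{\partial z_i}{\longrightarrow}L_{n-1}S\longrightarrow L_{[j,m]}S
\end{equation}
is null. Let $a=n-i+1$. If $a\leq j$, then the source is acyclic for $L_{[j,m]}$, and there is nothing to prove. Otherwise, by the naturality of (\ref{fracture}), the composite is the boundary of the restriction of $z_i$ to $L_{[a,m]}S$. This is zero if $a>m$.

So let $j<a\leq m$. Then $i>n-m\geq m-j$. If $j=0$, then $m<i$, and the restriction vanishes by Theorem \ref{extension}(b). If $j\geq1$, then $[j,m]$ has at most $i$ elements, and the restriction lifts to $L_{[j,m]}S$ by Theorem \ref{extension}(a). In both cases, its boundary is null. This proves the claim.

Therefore, after applying $L_{[j,m]}$, the module $C_i$ becomes equivalent to
\[L_{n-1}S\vee\Sigma^{1-2i}L_{n-i}S,\]
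compatibly with the unit. The functor $L_{[j,m]}$ is a monoidal localization, and $L_mY\wedge_SZ\simeq L_{[j,m]}Y\wedge_SZ$ for every $S$-module $Y$. Also, $L_rS\wedge_SL_{r'}S\simeq L_{\min(r,r')}S$. So (c) follows by expanding the product in Theorem \ref{main}.

Finally, assume (b), and suppose that $2m>n+j$. Put $i=m-j$, so that $i>n-m$. Then the interval $[m,n]$ has at most $i$ elements. By Theorem \ref{extension}(a), the classes $y_i^{(n)}$ and $y_i^{(m)}$ have the same image in $\pi_\ast L_{K(m)}L_{K(n)}S$.

Let $Z_0$ be a finite spectrum with completion $Z$, let $\End=Z_0\wedge DZ_0$, and let $\eta$ be its unit. The retraction is adjoint to a map
\[g\colon L_mL_{K(n)}S\to L_mS\wedge\End\]
whose restriction to $L_mS$ is $1\wedge\eta$. Applying $L_{K(m)}$ to $g$ shows that $g(y_i^{(n)})$ maps to
\[y_i^{(m)}\wedge\eta\in\pi_\ast(L_{K(m)}S\wedge\End).\]
In particular, this class comes from $L_mS\wedge\End$.

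Now pass to $K(j)$-homology. The class $\eta$ is nonzero there, since $Z_0$ has type $j$. By the K\"unneth formula, $y_i^{(m)}$ must lie in the image of $K(j)_\ast S\to K(j)_\ast L_{K(m)}S$. But $1\leq i\leq m-j$. So Theorem \ref{basis}, with $h=m$ and $t=j$, says that $1$ and $y_i^{(m)}$ are distinct members of a basis. This is a contradiction.
\end{proof}

\begin{Rk}
The same application of Theorem \ref{basis} shows that Theorem \ref{extension} is sharp. For $i<h\leq p-2$, the class $y_i^{(h)}$ does not lift to $L_{[h-i,h]}S$, because it is independent of the unit in $K(h-i)$-homology.
\end{Rk}

\begin{Ex}
For $n=2$ and $p\geq5$, both attaching maps vanish, and Theorem \ref{main} is the known splitting. For $n=3$ and $p\geq5$, there is one nonzero attaching map. It is the boundary $\Sigma^{-4}L_1S\to L_2S$ of the class $y_2^{(2)}\in\pi_{-3}L_{K(2)}S$. If $C$ is its cofiber, then
\[L_2L_{K(3)}S\simeq C\vee\Sigma^{-1}C\vee\bigvee_{d\in\{5,6,8,9\}}\Sigma^{-d}H\Q_p.\]
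Thus, the overlap at height three contains the predicted summands $L_2S$ and $\Sigma^{-3}L_1S$ only as the two cells of $C$. They are joined by the three-dimensional class of the height two stabilizer group.
\end{Ex}

\end{document}
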